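\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{observation}{Observation}
\newtheorem{corollary}{Corollary}
\newcommand{\Factor}{\mathrm{Factor}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\PP}{\mathrm{P}}

\begin{document}

\title{No Dichotomy for Generalized Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a fixed finite set of Boolean relations. In the problem $\Factor(\Gamma)$ each vertex of a graph carries a relation from $\Gamma$ on its incident edges, and we look for a set of edges that satisfies all of them. These problems include matchings and general matchings in graphs of bounded degree. They are also known as Boolean edge CSPs, and as generalized satisfiability with two occurrences per variable. Since the work of Istrate (1997) and Feder (2001) it has been asked which of them are polynomial and which are NP-complete.

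We show that, unless $\PP=\NP$, no such classification exists: \emph{every} language in NP is polynomial-time equivalent to $\Factor(\Gamma)$ for some $\Gamma$. Hence, if $\PP\neq\NP$, some of these problems are NP-intermediate, and it is undecidable which of them are polynomial.
\end{abstract}

\section{Introduction}

Let $D$ be a finite alphabet and $\Gamma$ a finite set of relations over $D$. An instance of $\Factor(\Gamma)$ is a graph $G=(V,E)$, with loops and parallel edges allowed. Each vertex $v$ is given a relation $R_v\in\Gamma$ and a bijection between the coordinates of $R_v$ and the ends of edges at $v$. A \emph{solution} is a map $E\to D$ that induces a tuple of $R_v$ at every vertex $v$, and the question is whether one exists. In the \emph{Boolean} case $D=\{0,1\}$ a solution is a set of edges. If moreover each $R_v$ only requires the number of ones to lie in a set $B(v)$, we obtain the general matching (or general factor) problem of Lov\'asz.

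Much of the work on generalizations of matching is driven by one question: where exactly do the polynomial cases end and the NP-complete ones begin? When a variable may occur in any number of constraints, instead of two, Schaefer's dichotomy theorem \cite{Schaefer} gives a complete answer. Istrate \cite{Istrate} asked for a version of that theorem for two occurrences, that is, for the Boolean problems $\Factor(\Gamma)$. (Variables with a single occurrence change nothing: take two copies of the instance and identify the two copies of each such variable.)

\medskip
{\bf Previous work.} For degree constraints the boundary lies at gaps of length two. Such gaps make the general matching problem NP-complete \cite{Lovasz}. If no set $B(v)$ has one, Cornu\'ejols \cite{Cor} finds a solution in polynomial time, and Dudycz and Paluch \cite{DP} find one of maximum weight; see also Kobayashi \cite{Kob}. A single degree constraint on regular graphs is studied in \cite{KLVY}.

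For arbitrary Boolean relations, suppose that $\Gamma$ contains the two \emph{constants} $\{(0)\}$ and $\{(1)\}$. Feder \cite{Feder} proved that $\Factor(\Gamma)$ is then NP-complete unless $\Gamma$ is in one of Schaefer's tractable classes or consists of delta-matroids. Polynomial algorithms have been published for many classes of delta-matroids \cite{Istrate,Feder,DF,GIM}, most notably for the even ones, by Kazda, Kolmogorov and Rol\'inek \cite{KKR}. The complete classification is stated as an open problem in, for example, \cite{SZ}, where the tractability of all delta-matroids is presented as the missing piece. Feder's theorem, however, does not cover sets $\Gamma$ that cannot express the constants.

\medskip
{\bf Our results.} We show that this remaining case is as rich as NP itself. A \emph{CNF reduction} to a language $L$ is a polynomial algorithm that maps its input to an equivalent conjunction of disjunctions of statements of the form ``$x\in L$''. It is a special nonadaptive Turing reduction.

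\begin{theorem}\label{thm:main}
For every $L\in\NP$ there is a finite set $\Gamma$ of Boolean relations such that $L$ has a polynomial many-one reduction to $\Factor(\Gamma)$, and $\Factor(\Gamma)$ has a CNF reduction to $L$. The first reduction produces simple planar bipartite graphs. The set $\Gamma$ can be computed from a polynomially clocked nondeterministic machine for $L$.
\end{theorem}

Thus some Boolean factor problem is polynomially equivalent to graph isomorphism, and another to integer factoring. If $\PP\ne\NP$, the answer to Istrate's question is negative.

Encoding a computation in a graph is easy. The difficulty is the reduction back to $L$, because an instance may connect the Boolean coordinates in any way, and the problem must not become any harder as a result. We design relations that, on all but a few tuples, only prescribe the parity of the degree. A connected instance can then fail only if its total parity is wrong. The exceptional tuples are arranged so that their contributions to the parity cancel when the coordinates are connected as intended. Our structural result, Theorem~\ref{thm:structure}, deals with all other ways of connecting them. After a decomposition along $2$-edge cuts, each of them either has a solution that is easy to detect or has no solution.

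The relations we use have large arity, are not symmetric, and do not express the constants. We do not address the case with constants or its weighted version.

\medskip
{\bf Related work.} The counting version behaves differently: Liu, Meng and Wang \cite{LMW} have recently given a dichotomy for all Boolean Holant problems, with no constants assumed. Classes of problems that represent all of NP were found by Feder and Vardi \cite{FV} among fragments of the logic SNP, and non-dichotomy results for infinite domains are due to Bodirsky and Grohe \cite{BG}.

We use several known ideas. Parity constraints with an odd total go back to Tseitin \cite{Tseitin}. The simulation of machines by tiles is classical \cite{vEB}, and locally checkable computations on grids were used by Naor and Stockmeyer \cite{NS}. The basic step in the proof of Lemma~\ref{lem:key} is the splitting-off operation for Eulerian graphs; see Fleischner \cite{Fle}.

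\medskip
{\bf Organization.} Section~\ref{sec:large} gives a simple construction over a large alphabet. Section~\ref{sec:structure} defines the Boolean relations and proves the structural theorem, with one technical lemma deferred to the Appendix. Section~\ref{sec:alg} turns this theorem into an algorithm. Section~\ref{sec:cons} derives Theorem~\ref{thm:main} and its consequences.

\section{Factors over a large alphabet}\label{sec:large}

We start with a standard tool. A \emph{parity system} is a graph with a \emph{sign} in $\mathbb F_2$ on each edge and a \emph{demand} in $\mathbb F_2$ at each node. A solution gives a value in $\mathbb F_2$ to each end of each edge, so that the two ends of an edge sum to its sign and the ends at a node sum to its demand. The \emph{total} of a subgraph is the sum of its signs and demands.

\begin{fact}\label{fact:parity}
A parity system is solvable if and only if every component has total $0$. The ends of a bridge have the same values in all solutions.
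\end{fact}

Indeed, necessity and the claim about bridges follow by adding up equations. For sufficiency, choose the values outside a spanning forest arbitrarily and proceed from the leaves.

\begin{lemma}\label{lem:grid}
For every $L\in\NP$ there is a finite set $\Delta$ of relations over a finite alphabet with the following properties.
\begin{enumerate}
\item $L$ has a polynomial many-one reduction to $\Factor(\Delta)$ that produces rectangular grids.
\item Given a connected instance of $\Factor(\Delta)$, in polynomial time we can either conclude that it is solvable, or compute a word $x$ such that it is solvable if and only if $x\in L$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Tiles.} We use a nondeterministic machine $M$ with one finite tape. The tape initially holds a word over $\{0,1,\sqcup\}$; let $x$ be its longest prefix over $\{0,1\}$. First $M$ deterministically finds the end of $x$ and clears the polynomially many cells that it will need. If it runs off the tape, it accepts. Otherwise it guesses and checks a certificate for $x\in L$ within these cells. Using a clock, we make all computations on a given tape have the same length, polynomial in $|x|$. After accepting, $M$ idles.

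A \emph{type} specifies which of the four directions $N,E,S,W$ are present, with at least one of $N,S$ and at least one of $E,W$. If $S$ is absent, it also specifies a letter from $\{0,1,\sqcup\}$. A type without $S$ and $W$ is an \emph{origin}. A \emph{rectangle} is a grid graph whose vertices have the types that fit their positions.

The usual tableau construction gives a finite set of colours and, for each type, a set of allowed colourings of its directions. Vertical edges carry the tape symbols and the state, and horizontal edges carry the moves of the head. The bottom row emits the initial configuration, and each further row performs one step. A rectangle of height $h$ is then colourable if and only if some computation on its bottom word does not reject within $h-1$ steps.

To decide this, simulate any one computation for $h-1$ steps. If it runs off the tape or does not finish, the rectangle is colourable. Otherwise all computations finish, and it is colourable if and only if $x\in L$.

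\emph{Relations.} A \emph{side} is a type together with one of its directions. An $E$-side and a $W$-side are \emph{compatible} if their types agree on the presence of $N$ and on the presence of $S$. An $N$-side and an $S$-side are compatible if their types agree on the presence of $E$ and on the presence of $W$. All other pairs of sides, including equal ones, are incompatible.

A letter of our alphabet consists of a label and a bit. A label is a colour, or a subset of $\{\alpha,\beta,\gamma,\delta\}$, or an \emph{alarm}. There is one alarm for each incompatible pair $\{s,s'\}$, and it is permitted only on the sides $s$ and $s'$. The set $\Delta$ has one relation for each type, with one coordinate for each direction present. This relation has tuples of two kinds.
\begin{itemize}
\item \emph{Tile tuples.} The labels form an allowed colouring and all bits are $0$.
\item \emph{Probe tuples.} Every label is a subset or a permitted alarm. Write $N,E,S,W$ for the labels, reading alarms and absent directions as $\emptyset$. We require
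\[
\alpha\in E\iff\gamma\in N,\qquad \alpha\in W\iff\beta\in N,\qquad \gamma\in S\iff\delta\in E .
\]
Call the vertex \emph{hit} if $\beta\in S$ and $\delta\notin W$. If there is no alarm, we also require the bits to sum to $[\text{origin}]+[\text{hit}]$ modulo $2$.
\end{itemize}

\emph{Analysis.} In a solution of a connected instance all tuples are of the same kind. By Fact~\ref{fact:parity}, valid probe labels can be completed with bits if and only if there is an alarm, or the number of origins plus the number of hit vertices is even.

If some edge joins incompatible sides, put their alarm on it and $\emptyset$ on all other edges. The instance is then solvable. So suppose that all edges join compatible sides. Then no alarm can be used.

Let $e(v)$ and $n(v)$ be the eastern and northern neighbours of $v$; these are partial injections. If both are defined, then by compatibility so are $n(e(v))$ and $e(n(v))$. Let $P$ be the set of vertices with $\alpha\in E$. It can be any set of vertices having both $E$ and $N$. By the three equivalences, the set of hit vertices is $n(e(P))\setminus e(n(P))$. If $n(e(v))\ne e(n(v))$ for some $v$, then one of $P=\emptyset$ and $P=\{v\}$ gives a solution. If there is no origin, $P=\emptyset$ gives one.

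In the remaining case $e$ and $n$ commute and there is an origin $o$. Going east from $o$, or north from $o$, traces a simple path. By compatibility and commutation, the map $(i,j)\mapsto n^j(e^i(o))$ is defined on the whole rectangle spanned by these two paths, and it preserves neighbours and absent directions. It is onto because the instance is connected. It is injective because $i$ and $j$ are the numbers of steps that can be made west and south. So the instance is a rectangle. It has exactly one origin and no vertex can be hit, so it is solvable if and only if it is colourable.

This proves the second property. For the first, map $x$ to a sufficiently large rectangle with bottom word $x\sqcup\cdots\sqcup$.
\end{proof}

\section{Structure of Boolean factors}\label{sec:structure}

In this section and the next, $\Delta$ is an arbitrary finite set of relations of positive arity over $D=\{0,\dots,|D|-1\}$. Fix an even number $m\ge\max(6,2|D|)$.

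We replace each coordinate by a \emph{bundle} of $m$ \emph{blocks}, where a block consists of nine Boolean coordinates. A block is \emph{constant} in a tuple if its nine entries are equal. A \emph{coincidence} is an unordered pair of constant blocks that lie in the same bundle and have the same value. The \emph{charge} of a tuple is the number of constant blocks plus the number of coincidences, modulo $2$.

\begin{definition}
For $R\in\Delta$ of arity $r$ and $c\in\mathbb F_2$, the Boolean relation $R^c$ has $r$ bundles and contains tuples of two kinds.
\begin{itemize}
\item \emph{Quiet tuples.} Each bundle has at most four constant blocks, and the sum of all entries equals $c$ plus the charge, modulo $2$.
\item \emph{Loud tuples.} All blocks are constant, and $(\min(w_i,m-w_i))_{i=1}^r\in R$, where $w_i$ is the number of all-one blocks in the $i$-th bundle.
\end{itemize}
Let $\Gamma_\Delta=\{R^c: R\in\Delta,\ c\in\mathbb F_2\}$.
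\end{definition}

All arities are even, and every $R^c$ is closed under complementing all entries. In a loud tuple $w_i\ne m/2$, because $m/2\notin D$.

It is convenient to allow \emph{signed} instances, in which each edge has a sign and the values at its two ends must sum to that sign. Ordinary instances have all signs $0$. Let $c_v$ be the superscript of the relation at $v$. A connected instance is \emph{even} or \emph{odd} according to the sum of all $c_v$ and all signs. Adding up the equations at the vertices gives the following.

\begin{fact}\label{fact:charge}
If every vertex is quiet in a solution of an odd instance, then the total charge is odd.
\end{fact}

With an instance $G$ we associate a parity system $G^*$. Each vertex $v$ is replaced by a \emph{centre} of demand $c_v$, also denoted by $v$, and by one node of demand $0$ for each of its blocks. A block node takes over the nine edge ends of the block and is joined to its centre by a \emph{stem} of sign $0$. We call the edges of $G$ \emph{wires}, to tell them from stems. All degrees in $G^*$ are even. A solution of $G^*$ with no constant block is a solution of $G$.

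The key technical lemma says that constant blocks can nearly always be avoided. It is proved in the Appendix.

\begin{lemma}\label{lem:key}
Let $H$ be a solvable parity system with at most ten nodes of odd degree. Suppose that some nodes of degree ten, called blocks, have nine distinguished ends each. Call a block \emph{tied} if all nine lie on bridges, and \emph{constant} in a solution if all nine have the same value.
\begin{enumerate}
\item At most one block is tied. If $H$ has at most eight nodes of odd degree, none is.
\item $H$ has a solution with no constant block, unless some block is tied and is constant in every solution.
\end{enumerate}
\end{lemma}

Applying it to $G^*$ we obtain:

\begin{observation}\label{obs:even}
Every even instance is solvable.
\end{observation}

All cuts of an instance have even size. We first dispose of the cuts of size two. Call an instance \emph{reduced} if it is connected, odd, and has no $2$-edge cut.

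\begin{lemma}\label{lem:cuts}
Given an odd instance $G$, in polynomial time we can compute reduced instances $G_1,\dots,G_p$ such that $G$ is solvable if and only if some $G_i$ is.
\end{lemma}

\begin{proof}
Suppose that two edges, whose signs sum to $s$, form a cut with shores $A$ and $A'$. Both shores are connected, since $G$ has no bridge. Let $G_A^\sigma$ be the instance on $A$ in which the two loose ends are joined by an edge of sign $\sigma$, and define $G_{A'}^\sigma$ likewise.

The instance $G$ is solvable if and only if both $G_A^\sigma$ and $G_{A'}^{\sigma+s}$ are solvable for some $\sigma$. Indeed, two such solutions fit together after complementing one of them if necessary. For each $\sigma$, one of these two instances is odd. The other is even, and hence solvable. So $G$ is solvable if and only if the odd version of $G_A$ or the odd version of $G_{A'}$ is solvable. We recurse on both. The vertex sets of the final instances partition $V$.
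\end{proof}

For the rest of this section $G$ is reduced. We describe two ways of producing an odd charge with few constant blocks, and then show that if both fail, only the intended solutions can exist.

\subsection{One constant block}

A \emph{link} is a pair of distinct blocks joined by nine wires of the same sign, which we call the sign of the link. In any solution, the two blocks of a link are both constant or both nonconstant.

Let $T$ be a block at a vertex $v$. The system $H_T$ is obtained from $G^*$ by adding $1$ to the demand of $v$ and replacing the node $T$ by ten leaves of demand $0$, one for each of its ends. These leaves are the only nodes of odd degree. The total of $H_T$ is $0$, but $H_T$ may be disconnected. We call $T$ \emph{live} if $H_T$ is solvable. A solution of $H_T$ in which no other block is constant is a solution of $G$, with charge $1$ at $v$ and $0$ elsewhere.

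\begin{lemma}\label{lem:live}
If some live block is not in a link, then $G$ is solvable.
\end{lemma}

\begin{proof}
Let $T$ be such a block, at the vertex $v$. By Lemma~\ref{lem:key} we may assume that some block $U$, at a vertex $u$, is tied in $H_T$ and constant in its solutions. The nine wires of $U$ are bridges, and hence so is its stem. Behind each of these ten bridges there is a node of odd degree. So behind each there is exactly one of the ten leaves.

Suppose that the leaf of a wire of $T$ lies behind a wire of $U$. If there were any other nodes behind that wire, exactly two wires and no stem would leave the set of these nodes in $G^*$. This would give a $2$-edge cut of $G$. Hence that wire joins $U$ directly to $T$.

If the leaf of the stem of $T$ lies behind the stem of $U$, then all nine wires of $U$ go to $T$. Both blocks are constant in a solution of $H_T$, so these wires have the same sign. Then $T$ is in a link, contrary to the assumption.

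So the leaf of the stem of $T$, and with it the centre $v$, lies behind a wire of $U$. The other eight wires of $U$ go to $T$. The ninth wire $t$ of $T$ lies behind the stem of $U$, as does the centre $u$. Thus $G^*$ has a path that starts at $v$, goes along the stem to $T$, leaves $T$ along $t$, and reaches $u$ without visiting $U$.

Take a solution of $H_T$ and flip both ends of every edge of this path. This moves the additional demand from $v$ to $u$, keeps $U$ constant, and makes $T$ nonconstant. After complementing all values if necessary, we have a solution of $H_U$. In $H_U$ the block $T$ is tied: eight of its wires end in leaves, and $t$ is the only edge into the part that was behind the stem of $U$. So the unique tied block of $H_U$ is nonconstant, and Lemma~\ref{lem:key} applied to $H_U$ gives a solution of $G$.
\end{proof}

A block that is not live may still be constant in some solution, but it is never needed.

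\begin{lemma}\label{lem:dead}
In a solution of $G$ with the fewest constant blocks, every constant block is live.
\end{lemma}

\begin{proof}
Let $X$ be such a solution, and suppose that a block $T$ at $v$ is constant but not live. By complementing, we may assume that $T$ is all-zero. The number of components of $H_T$ with total $1$ is positive and even, so one of them, $C$, does not contain the centre $v$. It contains an even number $j$ of the leaves. All of them belong to wires of $T$, so $j\le 8$. The other nodes of $C$ are the centres and blocks of some set $A\subseteq V\setminus\{v\}$.

Delete from $G^*$ the edges of $C$ and the centres and blocks of $A$. Join each of the $j$ freed ends of $T$ to a new leaf of demand $0$, by an edge of sign $0$. The resulting system is connected. Its total is $0$, because $G^*$ and $C$ both have total $1$. It has $j\le8$ nodes of odd degree, so by Lemma~\ref{lem:key} it has a solution with no constant block. This solution gives the $j$ ends the value $0$, as $X$ does. Combining it with $X$ on $C$, we obtain a solution of $G$ whose constant blocks are just those of $X$ in $A$. This contradicts the choice of $X$.
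\end{proof}

\subsection{One or two constant links}

A \emph{test} consists of one or two links, together with constant values for their blocks that respect the signs. Its charge at a vertex is computed as if no other block were constant. A test is \emph{odd} if its total charge is odd.

The \emph{system of a test} is obtained from $G^*$ as follows. Add the charges to the demands of the centres, and delete the wires of the chosen links. Each of their blocks becomes a leaf, and we give it its constant value as the demand. The test \emph{passes} if this system is solvable.

\begin{lemma}\label{lem:test}
If an odd test passes, then $G$ is solvable. If an odd test does not pass, then it consists of two links whose deletion splits $G$ into two components, each of total $1$ in the system of the test. Both links join these two components.
\end{lemma}

\begin{proof}
The system has at most four nodes of odd degree. If it is solvable, then by Lemma~\ref{lem:key} it has a solution in which no other block is constant. Nine equal values sum to that value modulo $2$, so together with the test this is a solution of $G$ in which all vertices are quiet.

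The system of an odd test has total $0$, because $G$ is odd and the two leaves of a link contribute the same as its nine signs. So it is solvable if it is connected. Deleting one link does not disconnect $G$, since there is no cut of size nine. The second statement now follows from Fact~\ref{fact:parity}.
\end{proof}

Two distinct bundles are \emph{matched} if they are joined by $m$ links of the same sign.

\begin{theorem}\label{thm:structure}
Let $G$ be a reduced instance in which every live block is in a link and no odd test passes. If $G$ is solvable, then every bundle is matched, and $G$ has a solution in which all vertices are loud.
\end{theorem}

\begin{proof}
Let $X$ be a solution with the fewest constant blocks. By Lemma~\ref{lem:dead}, its constant blocks are partitioned into links, which we call \emph{active}. Note that a link with both blocks in one bundle has sign $1$, for otherwise it would form an odd test by itself, and this test would pass. So the two blocks of a link never form a coincidence.

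\smallskip
\noindent{\bf Step 1: some vertex is loud.} Suppose not. By Fact~\ref{fact:charge} the total charge of $X$ is odd. The number of constant blocks is even, so the number of coincidences is odd. Call a pair of active links \emph{odd} if there is an odd number of coincidences between their blocks. Then an odd pair exists.

With its values from $X$, an odd pair is an odd test. It does not pass, so it splits $G$ into two parts as in Lemma~\ref{lem:test}. Choose an odd pair and one of its parts $S$ so that $S$ has as few vertices as possible.

The part $S$ has total $1$ with the charges of this test. It has total $0$ with the charges of $X$, because $X$ satisfies the corresponding equations. So an odd number of the constant blocks and coincidences of $X$ in $S$ are not counted by the test. These blocks belong to links with both ends in $S$, so their number is even. Each of these coincidences involves a link with both ends in $S$, and all coincidences involving such a link lie in $S$. Hence there is an odd pair $\{\ell,\ell'\}$ in which $\ell$ has both ends in $S$ and $\ell'$ has at least one.

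This pair also splits $G$ into two parts. The complement of $S$ is connected and contains no wire of $\ell$ or $\ell'$, so one of the new parts is contained in $S$. That part contains only one end of $\ell$, so it is smaller than $S$. This is a contradiction.

\smallskip
\noindent{\bf Step 2: every bundle $B$ at a loud vertex $v$ is matched.} All blocks of $B$ are constant, and so they are in links.

Suppose that some link $\ell$ has both blocks in $B$. Their values are opposite. Not all blocks of $B$ are in links of this kind, as then exactly $m/2$ of them would be all-one. So some link $\ell'$ has exactly one block in $B$. The test formed by $\ell$ and $\ell'$ has exactly one coincidence, so it is odd. It passes by Lemma~\ref{lem:test}, since the wires of $\ell$ are loops. This is a contradiction.

Hence there are $m$ links with exactly one block in $B$. Group them by their other bundle and their sign, and suppose that there are at least two groups. Let $\ell$ be in a smallest group. There are at least $m/2\ge 3$ links $\ell'$ in the other groups. For each of them, give the blocks of $\ell$ and $\ell'$ in $B$ the same value. The two remaining blocks lie in different bundles or have different values, so this test has exactly one coincidence and is odd.

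None of these tests passes. So $\ell$ joins $v$ to another vertex $v'$, and deleting $\ell$ and any one $\ell'$ separates $v$ from $v'$. Take a simple path from $v$ to $v'$ that avoids $\ell$. It uses a wire of every $\ell'$. But all these wires are incident to $v$, and the path has only one edge at $v$. This contradiction shows that there is a single group, so $B$ is matched.

\smallskip
A bundle matched to a bundle of a loud vertex has $m>4$ constant blocks, so its own vertex is loud as well. Since $G$ is connected, the theorem follows.
\end{proof}

\section{Algorithm for reducing Boolean factors to $\Factor(\Delta)$}\label{sec:alg}

Suppose that every bundle of a connected instance $G$ is matched. Replace each pair of matched bundles by a single edge and each $R^c$ by $R$. This gives a connected instance $\overline G$ of $\Factor(\Delta)$. When all blocks are constant, two matched bundles have the same value of $\min(w,m-w)$, whatever their sign, and this value can be any element of $D$. So $G$ has a solution with all vertices loud if and only if $\overline G$ is solvable.

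\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
\smallskip
{\bf\em Algorithm 1. Reduction of a connected instance $G$ of $\Factor(\Gamma_\Delta)$}
\begin{enumerate}
\item If $G$ is even, output \emph{true}.
\item Compute the reduced instances $G_1,\dots,G_p$ of Lemma~\ref{lem:cuts}.
\item If some $G_i$ has a live block that is not in a link, or an odd test that passes, output \emph{true}.
\item Otherwise output the disjunction of the statements ``$\overline{G_i}$ is solvable'', over those $i$ for which every bundle of $G_i$ is matched. The empty disjunction is \emph{false}.
\end{enumerate}
\end{minipage}}
\medskip

\begin{theorem}\label{thm:boolean}
For every finite set $\Delta$ of relations over a finite alphabet, $\Factor(\Delta)$ has a polynomial many-one reduction to the Boolean problem $\Factor(\Gamma_\Delta)$. Conversely, $\Factor(\Gamma_\Delta)$ has a CNF reduction to the connected instances of $\Factor(\Delta)$.
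\end{theorem}

\begin{proof}
Step 1 of Algorithm 1 is correct by Observation~\ref{obs:even}, Step 3 by Lemmas~\ref{lem:cuts}, \ref{lem:live} and~\ref{lem:test}, and Step 4 by Theorem~\ref{thm:structure}. There are $O(|V|)$ blocks and $O(|V|^2)$ tests, and each is checked in linear time using Fact~\ref{fact:parity}. Taking the conjunction over the components of the input gives the CNF reduction.

For the other direction, take an instance of $\Factor(\Delta)$. Replace each edge by $9m$ parallel edges that match the two bundles, with sign $0$. In each component, replace $R$ by $R^1$ at one vertex and by $R^0$ at all others, so that the component is odd. In any solution, matched bundles carry the same values. Hence the vertices of a component are all quiet or all loud. If they were all quiet, matched bundles would contribute equally to the charge, contrary to Fact~\ref{fact:charge}. So the new instance is solvable if and only if the original one is.
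\end{proof}

\section{Consequences for the classification}\label{sec:cons}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Delta$ from Lemma~\ref{lem:grid}, and let $\Gamma$ consist of $\Gamma_\Delta$ and the binary equality relation. Both constructions are effective.

Lemma~\ref{lem:grid} and Theorem~\ref{thm:boolean} reduce $L$ to instances of $\Factor(\Gamma_\Delta)$ on grids with parallel edges. Subdividing each edge with an equality vertex makes the graph simple and bipartite, and keeps it planar.

Conversely, given an instance of $\Factor(\Gamma)$, delete the components that consist only of equality vertices and suppress all other equality vertices. Apply the CNF reduction of Theorem~\ref{thm:boolean}. By Lemma~\ref{lem:grid}, each of its queries can be replaced either by \emph{true} or by a statement ``$x\in L$''. Finally, drop the clauses that contain \emph{true}.
\end{proof}

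\begin{corollary}
Assume that $\PP\ne\NP$.
\begin{enumerate}
\item There is a finite set $\Gamma$ of Boolean relations such that $\Factor(\Gamma)$ is neither in $\PP$ nor NP-complete.
\item It is undecidable whether $\Factor(\Gamma)\in\PP$ for a given finite set $\Gamma$ of Boolean relations.
\end{enumerate}
\end{corollary}

\begin{proof}
Ladner \cite{Ladner} proved that if $\PP\neq\NP$, then some $L\in\NP\setminus\PP$ is not NP-complete under polynomial Turing reductions. Applying Theorem~\ref{thm:main} to this $L$ gives the first statement.

For the second, let $Q$ be a Turing machine. Let $L_Q$ be the set of words $x$ such that $x$ encodes a satisfiable formula or $Q$ does not halt within $|x|$ steps on the empty input. Compute $\Gamma$ for $L_Q$ by Theorem~\ref{thm:main}. If $Q$ never halts, then $L_Q$ contains all words, and $\Factor(\Gamma)\in\PP$. If $Q$ halts, then $L_Q$ differs from SAT on finitely many words, and $\Factor(\Gamma)$ is NP-complete.
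\end{proof}

\appendix

\section{Avoiding constant blocks}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Partition the ends at a node $U$ into \emph{branches}. Two ends are in the same branch if their edges lead to the same component of $H-U$, or if they are the two ends of a loop. An end lies on a bridge if and only if it is alone in its branch. For a block $U$, let $b(U)$ be the number of its distinguished ends that lie on bridges.

The degrees of the nodes behind a bridge have an odd sum, so one of these nodes has odd degree. Hence a tied block requires at least nine nodes of odd degree.

Let $U\ne U'$ be blocks. Consider the parts behind the bridges at $U$, except for the one containing $U'$, if any. Consider also the parts behind the bridges at $U'$, except for the one containing $U$, if any. All these parts are pairwise disjoint, and each contains a node of odd degree. Therefore
\begin{equation}\label{eq:two}
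b(U)+b(U')\le 10+2=12 .
\end{equation}
In particular at most one block is tied, which proves the first statement.

By Fact~\ref{fact:parity}, a tied block has the same values in all solutions. If it is nonconstant in them, we stop regarding it as a block. So it remains to prove the second statement when $b(U)\le8$ for every block $U$. We use induction on the number of blocks; if there are none, there is nothing to prove.

Choose a block $U$ with the largest value of $b(U)$. It has a distinguished end $e$ whose branch contains another end $g$. Choose a distinguished end $f\notin\{e,g\}$. Form a system $H'$ by moving $e$ and $f$ from $U$ to a new node of demand $1$, and adding $1$ to the demand of $U$. In $H'$ we no longer regard $U$ as a block.

The new node is connected to $U$ through $e$ and $g$. So the components and their totals are unchanged, and $H'$ is solvable. The nodes of odd degree are also unchanged. Every solution of $H'$ is a solution of $H$ in which $e$ and $f$ have different values, so that $U$ is nonconstant.

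Let $U'$ be any other block. By (\ref{eq:two}) and the choice of $U$, we have $b(U')\le 6$ in $H$. Splitting $U$ into two nodes divides at most one branch of $U'$, into at most two. So $b(U')$ grows by at most two, and $b(U')\le8$ in $H'$. The induction hypothesis applies to $H'$ and gives the required solution.
\end{proof}

\end{document}
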